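\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\CD}{\mathcal C_\Gamma}
\newcommand{\wM}{\widehat M}
\newcommand{\wP}{\widehat P}
\newcommand{\se}{\mathsf e}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
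\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title{The Calderón problem for connections at any fixed frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a connection on a vector bundle of any rank over a compact connected smooth Riemannian manifold with boundary is determined up to gauge by boundary measurements at one frequency. The frequency is arbitrary, nothing is assumed about the geometry, and the measurements may be confined to any nonempty open part of the boundary. More generally, in every dimension $m\geq2$, the local Cauchy data of a smooth operator of Laplace type determine the manifold, the metric, the bundle, the connection and the matrix potential up to the natural gauge. The operator need not be self-adjoint. We deduce uniqueness for a cubic equation and for the linearised Calderón problem for potentials on all such manifolds.
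\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}

Throughout, $(M,g)$ is a compact connected smooth Riemannian manifold of dimension $m\geq2$ with nonempty smooth boundary, and $E\to M$ is a smooth real or complex vector bundle of rank $n$. A smooth connection $\nabla$ on $E$ has a Laplacian $\Delta_{g,\nabla}=-\tr_g\nabla^2$, which equals $\nabla^*\nabla$ when $\nabla$ is compatible with a fibre metric. We write $\Delta_g$ for the nonnegative Laplacian on functions. We consider operators
\[
P=\Delta_{g,\nabla}+V,\qquad V\in C^\infty(M;\End E).
\]
Every second order operator on $E$ with principal symbol $|\xi|_g^2\id$ has this form for exactly one pair $(\nabla,V)$. For a nonempty open set $\Gamma\subset\del M$, the local Cauchy data of $P$ are
\[
\CD(P)=\{(u|_\Gamma,\nabla_\nu u|_\Gamma): u\in C^\infty(M;E),\ Pu=0,\ \supp(u|_{\del M})\subset\Gamma\},
\]
where $\nu$ is the outward unit normal. When the Dirichlet problem is uniquely solvable, this is the graph of the local Dirichlet-to-Neumann (DN) map. The Calderón problem for connections is to recover $\nabla$ from these data, up to pullback by an automorphism of $E$ equal to the identity over $\Gamma$.

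On a given surface, Hermitian connections and matrix potentials are determined by the full Cauchy data \cite{AGTU}. For scalar potentials on surfaces, see \cite{GT} for local data and \cite{CLT} for an unknown conformal class. For $m\geq3$, uniqueness was proved on certain conformally product geometries \cite{DKSU,Cek17,Cek25}, for Yang--Mills connections \cite{Cek20}, and in the real-analytic category \cite{GK}.

The strongest results for general smooth manifolds are in two recent preprints of OpenAI. The first \cite{OAIa} recovers $g$ from $\CD(\Delta_g)$ when $m\geq3$. The second \cite{OAIb} recovers $g$ together with a unitary connection on $M\times\C^2$, again for $m\geq3$. Both concern zero frequency and have no potential. A scalar potential is recovered together with the metric in \cite{CLLT}, assuming that both are real-analytic.

\subsection{Linear problem}

The equation at frequency $\lambda$ corresponds to $V=-\lambda^2$. Large frequencies were used to recover potentials in \cite{UW,MSS} and metrics in \cite{CKSU}, under conditions on the geodesic flow. St-Amant \cite[Theorem 1.1]{StA} proved the corresponding result for Hermitian connections on $M\times\C^n$, with $\Gamma=\del M$. There, $M$ is a simple surface, or else $m\geq3$ and $M$ has a strictly convex boundary, a strictly convex function and no geodesic that self-intersects on the boundary. The two connections must agree near $\del M$. The frequency must exceed a threshold depending on both connections and avoid an exceptional set. We remove all of these hypotheses.

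\begin{thm}\label{thm:connections}
Let $\nabla_1$ and $\nabla_2$ be compatible connections on a Hermitian bundle $E$ over $(M,g)$. Let $\Gamma\subset\del M$ be nonempty and open, and let $\lambda\geq0$. Then
\[
\CD(\Delta_{g,\nabla_1}-\lambda^2)=\CD(\Delta_{g,\nabla_2}-\lambda^2)
\]
if and only if $\nabla_1=\Phi^*\nabla_2$ for a smooth unitary automorphism $\Phi$ of $E$ with $\Phi|_\Gamma=\id$.
\end{thm}

This is a special case of a theorem in which everything is unknown. There is then one more gauge, which comes from the identity
\begin{equation}\label{eq:conformal}
e^{-2\omega}c^{-1}(\Delta_{g,\nabla}+V)\,c=\Delta_{e^{2\omega}g,\nabla}+e^{-2\omega}\bigl(V+c^{-1}(\Delta_gc)\bigr),\qquad c=e^{\frac{m-2}2\omega},
\end{equation}
valid for $\omega\in C^\infty(M;\R)$.

\begin{thm}\label{thm:main}
For $j=1,2$, let $P_j=\Delta_{g_j,\nabla_j}+V_j$ act on a bundle $E_j$ over $(M_j,g_j)$ as above, where $\nabla_j$ and $V_j$ are smooth but otherwise arbitrary. Suppose that $\Gamma$ is identified with a nonempty open subset of each boundary and that $E_1|_\Gamma$ is identified with $E_2|_\Gamma$. Then $\CD(P_1)=\CD(P_2)$ if and only if there are a diffeomorphism $F:M_1\to M_2$, a smooth bundle isomorphism $\Phi:E_1\to E_2$ covering $F$, and $\omega\in C^\infty(M_1;\R)$ such that, with $c=e^{(m-2)\omega/2}$,
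\begin{equation}\label{eq:gauge}
F^*g_2=e^{2\omega}g_1,\qquad \Phi^*\nabla_2=\nabla_1,\qquad \Phi^*V_2=e^{-2\omega}(V_1+c^{-1}\Delta_{g_1}c),
\end{equation}
and $F=\id$, $\Phi=\id$, $\omega=0$ and $\del_\nu c=0$ on $\Gamma$.
\end{thm}

The conformal factor disappears in the two most common situations.

\begin{coro}\label{coro:gauge}
Suppose that $\CD(P_1)=\CD(P_2)$ in Theorem \ref{thm:main}.
\begin{enumerate}
\item[(a)] If $(M_1,g_1)=(M_2,g_2)$, with the identity as the identification of $\Gamma$, then $F=\id$ and $\omega=0$. Hence $(\nabla_1,V_1)$ and $(\nabla_2,V_2)$ are gauge equivalent.
\item[(b)] If $V_1=V_2=-\lambda^2$, and $m\geq3$ or $\lambda\neq0$, then $F$ is an isometry.
\end{enumerate}
\end{coro}

Part (b) contains the main theorems of \cite{OAIa,OAIb} and extends them to every frequency and every bundle. As far as we know, part (a) is new for $m\geq3$ even for a scalar potential. Our results concern uniqueness only, and we use the smoothness of the coefficients throughout.

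The plan of the proof is that of \cite{OAIa,OAIb}. One attaches a common cap to both manifolds and pairs the solutions $u_1$ and $u_2$ that have the same source in the cap. Points are matched through the values of these solutions, as in \cite{LU01,LLS20}. To enlarge the matched region, one represents the map $u_2\mapsto u_1(x)$ by a density on a small sphere around $x$, bounds the density by comparing operators that raise and lower the degree of spherical harmonics, and shrinks the spheres in a continuity argument. The use of a conformal Killing equation for the first moment of the density comes from \cite{OAIb}. Coordinates made of quotients of solutions are used in \cite{LLS22,CLLT}. We do not rely on any result from the preprints \cite{OAIa,OAIb,CLLT}.

We carry out this plan with four ingredients. First, in place of a continued Green kernel, we study the smallest convex set on which $u_2$ controls $u_1$ near $x$, and we prove a comparison principle for it. Second, our spheres are the unit spheres of a negatively curved conformal metric, so that the Pestov identity bounds the density. Third, we expand the map $u_2\mapsto u_1$ to high order and estimate its coefficients by the same identity. This replaces the finite type property used in \cite{OAIb}, which fails on surfaces. Fourth, we show that interior points are never matched with boundary points, without any bound on the gauge. This is needed because the gauge is no longer unitary.

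\subsection{Nonlinear and linearised problems}

Let $\Lambda^\nabla_\lambda$ be the DN map of $(\Delta_{g,\nabla}-\lambda^2)u+|u|^2u=0$, defined for small boundary values when $\lambda^2$ is not a Dirichlet eigenvalue. In \cite[Theorem 1.3]{StA}, it is shown to determine $\nabla$ at large frequencies under a condition on pairs of intersecting geodesics. Its derivative at zero is the linear DN map \cite[Section 5.1]{StA}, so Theorem \ref{thm:connections} immediately gives the following.

\begin{coro}
Let $\nabla_1$ and $\nabla_2$ be Hermitian connections on $M\times\C^n$. If $\Lambda_\lambda^{\nabla_1}=\Lambda_\lambda^{\nabla_2}$ for one $\lambda\geq0$ at which both maps are defined, then $\nabla_1$ and $\nabla_2$ are gauge equivalent.
\end{coro}

Since $V$ may be triangular, Theorem \ref{thm:main} also settles the linearised problem for smooth potentials. See \cite{DKSjU} for harmonic functions on Euclidean domains and \cite{BLU} for analytic backgrounds.

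\begin{coro}\label{coro:products}
Let $q_1,q_2,f\in C^\infty(M;\C)$, and suppose that $0$ is not a Dirichlet eigenvalue of $\Delta_g+q_1$. If $\int_Mfu_1u_2\,dV_g=0$ for all solutions of $(\Delta_g+q_j)u_j=0$ with boundary values in $C_c^\infty(\Gamma)$, then $f=0$.
\end{coro}

\subsection{Plan of the paper}

Section \ref{sec:control} states a local continuation result, Theorem \ref{thm:local}, and studies controlling sets. Section \ref{sec:energy} contains the estimate on the sphere bundle. We prove Theorem \ref{thm:local} in Section \ref{sec:local} and deduce the results above in Section \ref{sec:global}.

\section{Pairs of solutions and controlling sets}\label{sec:control}

\subsection{Setting}

We write $x=(x',x_m)\in\R^m$, $e_m=(0,1)$ and $B_\rho=\{|x|<\rho\}$. For a set $X$, we put $X^-=X\cap\{x_m<0\}$. Let $X$ be an open ball centred at $0$, and let
\[
P_j=-g_j^{ab}\del_a\del_b+A_j^a\del_a,\qquad j=1,2,
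\]
act on $\R^n$-valued functions, where the metrics $g_j$ and the real matrices $A_j^a$ are smooth on $\overline X$. Let $\cS$ be a vector space of pairs $u=(u_1,u_2)$ such that $P_ju_j=0$ in $X$ and $u_1=u_2$ in $X^-$. A \emph{pair} will always mean an element of $\cS$. We assume the following.
\begin{enumerate}
\item[(H1)] $P_1=P_2$ in $X^-$, $g_2(0)$ is Euclidean, and $g_1^{-1}-g_2^{-1}$ is trace-free with respect to $g_2$.
\item[(H2)] $\cS$ contains the constants $(e,e)$, $e\in\R^n$. There are pairs $z^1,\dots,z^m$ such that the first entries of $z_1^a$ and $z_2^a$ coincide in $X$, and these $m$ functions are coordinates near $0$.
\item[(H3)] Let $K\subset X$ be compact with $\R^m\setminus K$ connected. If $v$ is smooth near $K$ and $P_2v$ vanishes to infinite order on $K$, then $v$ can be approximated by functions $u_2$, $u\in\cS$, uniformly on $K$ together with any finite number of derivatives.
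\item[(H4)] There are bounded maps $G_j:L^2(X)\to H^2(X)$ with $P_jG_j=\id$ and with $G_jP_j=\id$ on $C_c^\infty(X)$, such that $G_1f=G_2f$ in $X^-$ whenever $f$ has compact support in $X^-$.
\end{enumerate}

\begin{thm}\label{thm:local}
Under {\normalfont(H1)--(H4)}, there is a neighbourhood of $0$ in which $P_1=P_2$ and $u_1=u_2$ for all pairs $u$.
\end{thm}

\subsection{Carleman weights}

A smooth real function $\phi$ is a \emph{Carleman weight} for a metric $g$ at $x$ if $d\phi(x)\neq0$ and the Hessian $\nabla^2\phi$ has positive trace on every two-plane at $x$ that contains the gradient of $\phi$. This condition is open, and it depends only on the conformal class of $g$. It is preserved by composition with a convex function $\theta$ with $\theta'>0$. If $\phi$ has no critical points on a compact set, then $\theta\circ\phi$ is a Carleman weight there as soon as $\theta'>0$ and $\theta''/\theta'$ is large enough.

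Let $P$ be a smooth system with principal symbol $|\xi|^2_g\id$. If $\phi$ is a Carleman weight on the closure of a bounded open set $U$, then Hörmander's estimate \cite[Chapter VIII]{Hor}, \cite{LRL} states that
\begin{equation}\label{eq:carleman}
\tau^{3/2}\norm{e^{\tau\phi}v}_{L^2}+\tau^{1/2}\norm{e^{\tau\phi}dv}_{L^2}\leq C\norm{e^{\tau\phi}Pv}_{L^2},\qquad v\in C_c^\infty(U),
\end{equation}
for large $\tau$. The estimate for systems follows from the scalar one by absorbing the lower order terms, and it also holds for $P^*$. It implies unique continuation and the usual propagation of smallness: if $\Sigma$ is open and connected, $\Sigma'\Subset\Sigma$, and $O\Subset\Sigma$ is a ball, then there is $\vartheta\in(0,1)$ such that
\begin{equation}\label{eq:smallness}
\norm v_{L^2(\Sigma')}\leq C\norm v_{L^2(\Sigma)}^{1-\vartheta}\norm v_{L^2(O)}^{\vartheta}\qquad\text{whenever }Pv=0\text{ in }\Sigma.
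\end{equation}
Interior estimates on small balls turn weighted $L^2$ bounds for solutions into weighted pointwise bounds, at the cost of a factor $C_\delta e^{\delta\tau}$ for any $\delta>0$. We use this repeatedly.

\begin{lem}\label{lem:carleman}
Let $P$ be as above.
\begin{enumerate}
\item[(a)] Let $\phi$ be a Carleman weight on a compact set $W$, let $W'$ be a neighbourhood of $\del W$, and let $\delta>0$. Then $\sup_We^{\tau\phi}|v|\leq Ce^{\delta\tau}\sup_{W'}e^{\tau\phi}|v|$ for all $\tau\geq0$ and all solutions of $Pv=0$ in $W\cup W'$.
\item[(b)] Let $\phi$ and $U$ be as in \eqref{eq:carleman}. For $\tau\geq0$ and $f\in L^2(U)$, the equation $Pw=f$ has a solution with $\norm{e^{-\tau\phi}w}_{L^2(U)}\leq C\norm{e^{-\tau\phi}f}_{L^2(U)}$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat large $\tau$. For (a), apply \eqref{eq:carleman} to $\chi v$, where $\chi\in C_c^\infty(W^{\intr})$ equals $1$ outside a small neighbourhood of $\del W$. Part (b) follows from \eqref{eq:carleman} for $P^*$ and the Hahn--Banach theorem.
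\end{proof}

We will use the barriers
\[
\beta_q(x)=x_m-C_0x_m^2+|x'-q|^2,\qquad q\in\R^{m-1}.
\]
Choose $C_0$ large and then $\rho_0\leq1/(2C_0)$ small, so that $-\beta_q$ is a Carleman weight for $g_1$ on $\overline B_{\rho_0}$ for all $|q|\leq\rho_0$. For $\rho\leq\rho_0$, put $W_{\rho,\delta}=\overline B_\rho\cap\{x_m\geq-\delta\}$. There is $c_\rho>0$ such that, for $|q|\leq\rho/4$ and all small $\delta$,
\begin{equation}\label{eq:barrier}
\beta_q>c_\rho\text{ on the spherical part of }\del W_{\rho,\delta},\qquad \beta_q>-2\delta\text{ on its flat part}.
\end{equation}

\subsection{Controlling sets}

\begin{defi}
A compact set $K\subset X$ \emph{controls} $x\in X$ if, for every open neighbourhood $U\Subset X$ of $K$, there are a neighbourhood $W$ of $x$ and a constant $C$ such that $\sup_W|u_1|\leq C\sup_U|u_2|$ for all pairs $u$.
\end{defi}

A point of $X^-$ is controlled by itself. By (H2), the empty set controls no point.

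\begin{lem}\label{lem:intersection}
If $K_1$ and $K_2$ control $x$ and $\R^m\setminus(K_1\cup K_2)$ is connected, then $K_1\cap K_2$ controls $x$.
\end{lem}

\begin{proof}
Let $U$ be an open neighbourhood of $K_1\cap K_2$. Choose a smooth function $\theta$ equal to $1$ near $K_1\setminus U$ and to $0$ near $K_2\setminus U$. Choose a compact neighbourhood $Z$ of $K_1\cup K_2$ with connected complement, and neighbourhoods $U_j\subset Z$ of $K_j$, so small that
\[
Z\cap\supp d\theta\subset U,\qquad U_2\cap\supp\theta\subset U,\qquad U_1\cap\supp(1-\theta)\subset U.
\]
Let $\chi\in C_c^\infty(U)$ equal $1$ near $Z\cap\supp d\theta$. If $u$ is a pair with $\sup_U|u_2|\leq1$, then $v=\theta u_2-G_2(\chi[P_2,\theta]u_2)$ solves $P_2v=0$ near $Z$. Moreover, $|v|\leq C$ on $U_2$ and $|u_2-v|\leq C$ on $U_1$. By (H3), there is a pair $u'$ with $|u_2'-v|\leq1$ on $Z$. Now $u_1'$ is bounded near $x$ because $K_2$ controls $x$, and $u_1-u_1'$ is bounded near $x$ because $K_1$ does.
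\end{proof}

The next lemma is the only place where we use the equality in (H4). Its proof and that of Lemma \ref{lem:comparison} are modelled on the series arguments used to extend separately harmonic functions, see \cite{Zer} and \cite{OAIa}.

\begin{lem}\label{lem:halfball}
For every small $\rho>0$, there is $\rho'\in(0,\rho)$ such that $\overline B_{3\rho}\cap\{y_m\geq0\}$ controls every $x\in B_{\rho'}$ with $x_m\geq0$.
\end{lem}

\begin{proof}
Let $\Sigma=\{2\rho<|y|<5\rho\}$ and $\Sigma'=\{3\rho\leq|y|\leq4\rho\}$, and let $O\Subset\Sigma^-$ be a ball. We first show that, for some $\rho'$ and every $f\in L^2(\Sigma')$, there is $w$ such that
\begin{equation}\label{eq:shell}
P_1w=0\text{ in }B_{\rho'},\qquad w=G_2f\text{ in }B_{\rho'}^-,\qquad |w|\leq C\norm f_{L^2}.
\end{equation}
Assume $\norm f_{L^2}=1$. For $\psi\in L^2(B_\rho)$, the function $G_2^*\psi$ is annihilated by $P_2^*$ in $\Sigma$. By \eqref{eq:smallness} and Young's inequality,
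\[
|(G_2f,\psi)|\leq e^{-k}\norm\psi_{L^2}+Ce^{C_1k}\norm{G_2^*\psi}_{L^2(O)},\qquad k=0,1,\dots
\]
The Hahn--Banach theorem gives $f_k\in L^2(O)$ with $\norm{f_k}_{L^2}\leq Ce^{C_1k}$ and $\norm{G_2(f-f_k)}_{L^2(B_\rho)}\leq e^{-k}$. The functions $v_k=G_1(f_{k+1}-f_k)$ solve $P_1v_k=0$ in $B_\rho$. They are $O(e^{C_1k})$ in $L^2(B_\rho)$ and, by (H4), $O(e^{-k})$ in $L^2(B_\rho^-)$. Apply Lemma \ref{lem:carleman}(a) on $W_{\rho/2,\delta}$ with $\phi=-\beta_0$ and $\tau=\kappa k$, where $\kappa=(C_1+1)/c_{\rho/2}$. By \eqref{eq:barrier},
\[
|v_k|\leq C_\delta e^{\kappa k(\beta_0+3\delta)-k}\qquad\text{on }W_{\rho/2,\delta}.
\]
Fix a small $\delta\leq1/(8\kappa)$, and choose $\rho'$ so that $B_{\rho'}\subset W_{\rho/2,\delta}\cap\{\beta_0\leq\delta\}$. Then $w=G_1f_0+\sum_kv_k$ satisfies \eqref{eq:shell}.

Now let $U$ be a neighbourhood of the half-ball. Choose $\chi\in C_c^\infty(U\cap B_{4\rho})$ equal to $1$ near $\overline B_{3\rho}\cap\{y_m\geq-\delta'\}$, for some $\delta'>0$. If $u$ is a pair with $\sup_U|u_2|\leq1$, then $\chi u_2=G_2(f'+f)$, where $f'$ and $f$ are the restrictions of $[P_2,\chi]u_2$ to $B_{3\rho}$ and to $\Sigma'$. Both are bounded in $L^2$, and $f'$ is supported in $\{y_m\leq-\delta'\}$. With $w$ as in \eqref{eq:shell}, the function $G_1f'+w$ is annihilated by $P_1$ in $B_{\rho'}\cap\{x_m>-\delta'\}$. By (H4), it equals $u_2=u_1$ in the part of this set where $x_m<0$. By unique continuation it equals $u_1$ in the whole set, and the required bound follows.
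\end{proof}

For $x$ near $0$, let $K(x)$ be the intersection of all compact convex sets that control $x$. The union of two compact convex sets has connected complement. Hence, by Lemma \ref{lem:intersection} and compactness, $K(x)$ itself controls $x$. Every compact convex neighbourhood of $K(x)$ controls all points near $x$, so $K$ is upper semicontinuous. We have $K(x)=\{x\}$ if $x_m<0$, and $K(x)\subset\{y_m\geq0\}$ if $x_m\geq0$.

\subsection{A comparison principle}

In this subsection, the points $x$ lie in the neighbourhood of $0$ where $K(x)$ is defined.

\begin{lem}\label{lem:comparison}
Let $W$ be compact, and let $Z\subset X$ be compact and convex with $K(x)\subset Z^{\intr}$ for $x\in\del W$. Let $\phi_1$ be a Carleman weight for $g_1$ on $W$, and let $\phi_2$ be a Carleman weight for $g_2$ on $Z$. Suppose that
\[
\phi_1(x)+\phi_2(y)\leq0\qquad\text{for }x\in\del W,\ y\in K(x).
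\]
Then every $x_0\in W^{\intr}$ is controlled by $Z\cap\{\phi_2\leq-\phi_1(x_0)\}$.
\end{lem}

\begin{proof}
Adding opposite constants to the weights, we may assume $\phi_1(x_0)=0$. Let $U$ be an open neighbourhood of $Z\cap\{\phi_2\leq0\}$. Choose $\delta>0$ and an open set $Z'\supset Z$ such that $\phi_2$ is a Carleman weight on $\overline{Z'}$ and $\overline{Z'}\cap\{\phi_2\leq7\delta\}\subset U$. Let $\chi$ be a smooth function of $\phi_2$, equal to $1$ for $\phi_2\leq6\delta$ and to $0$ for $\phi_2\geq7\delta$.

Let $u$ be a pair with $\sup_U|u_2|\leq1$. Lemma \ref{lem:carleman}(b) gives solutions of $P_2w_k=[P_2,\chi]u_2$ in $Z'$ with $\norm{e^{-k\phi_2}w_k}_{L^2}\leq Ce^{-6k\delta}$ for $k\geq0$. Set
\[
v_0=\chi u_2-w_0,\qquad v_k=w_{k-1}-w_k\quad(0<k<J),\qquad v_J=(1-\chi)u_2+w_{J-1}.
\]
These functions are annihilated by $P_2$ in $Z'$, and their sum is $u_2$. If $J$ is large enough, depending on $u$, then $\norm{e^{-k\phi_2}v_k}_{L^2}\leq Ce^{-5k\delta}$ for all $k\leq J$, with $C$ independent of $u$. Approximate $v_1,\dots,v_J$ on $Z$ using (H3), and add the errors to $v_0$. This writes $u=\sum_{k=0}^Ju^k$ as a sum of pairs with
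\[
|u_2^k|\leq Ce^{k(\phi_2-4\delta)}\qquad\text{on }Z.
\]
For $x\in\del W$, the set $Z^{\intr}\cap\{\phi_2<\delta/2-\phi_1(x)\}$ is a neighbourhood of $K(x)$. By compactness of $\del W$, we get $|u_1^k|\leq Ce^{-k(\phi_1+3\delta)}$ on a fixed neighbourhood of $\del W$. Lemma \ref{lem:carleman}(a) then gives $|u_1^k|\leq Ce^{-k(\phi_1+2\delta)}$ on $W$. Summing over $k$ bounds $u_1$ on $W\cap\{\phi_1>-\delta\}$.
\end{proof}

\begin{lem}\label{lem:touching}
Let $y_0$ be an extreme point of $K(x_0)$. There are no smooth functions $\phi_1$ near $x_0$ and $\phi_2$ near $K(x_0)$ with the following three properties.
\begin{enumerate}
\item[(i)] $\phi_1(x)+\phi_2(y)\leq\phi_1(x_0)+\phi_2(y_0)$ for $x$ near $x_0$ and $y\in K(x)$.
\item[(ii)] $\phi_1$ is a Carleman weight for $g_1$ at $x_0$, and $\phi_2$ is a Carleman weight for $g_2$ at each point where it attains its maximum on $K(x_0)$.
\item[(iii)] $\del_e\phi_2>0$ on $K(x_0)$ for some constant vector $e$.
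\end{enumerate}
\end{lem}

\begin{proof}
Suppose that they exist, with $\phi_1(x_0)=\phi_2(y_0)=0$. For some $\delta>0$, the function $\phi_2$ is a Carleman weight on $K(x_0)\cap\{\phi_2\geq-2\delta\}$. Replace it by $\theta\circ\phi_2$, where $\theta$ is convex, $\theta'>0$, $\theta$ is the identity on $[-\delta,\infty)$, and $\theta''/\theta'$ is large on $(-\infty,-2\delta]$. The three properties persist, since $\theta\circ\phi_2\leq\max(\phi_2,-\delta)$. We may thus assume that $\phi_2$ is a Carleman weight with $\del_e\phi_2>0$ on a compact convex neighbourhood $Z$ of $K(x_0)$.

Apply Lemma \ref{lem:comparison} on the ball $|x-x_0|\leq\rho$ to the weights $\phi_1+\kappa(\rho^2-|x-x_0|^2)$ and $\phi_2$, with $\kappa$ and $\rho$ small. It shows that $K_1=Z\cap\{\phi_2\leq-\kappa\rho^2\}$ controls $x_0$. So does the convex set $K_2=Z\cap(K(x_0)-[0,\infty)e)$. A ray with direction $e$ starting in $Z\setminus(K_1\cup K_2)$ never meets $K_1\cup K_2$, so this union has connected complement. By Lemma \ref{lem:intersection}, $K_1\cap K_2$ controls $x_0$.

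By (i), $y_0+\tau e\notin K(x_0)$ for $\tau>0$. Hence $y_0$ is also an extreme point of $K_2$, and $K_2\setminus\{y_0\}$ is convex. The convex hull of $K_1\cap K_2$ therefore controls $x_0$ and omits $y_0$. This contradicts the definition of $K(x_0)$.
\end{proof}

\subsection{Controlling sets near the origin}

\begin{prop}\label{prop:small}
As $x\to0$, we have $\max_{y\in K(x)}|y-x|=o(|x|)$.
\end{prop}

\begin{proof}
\emph{Step 1: a linear bound.} Choose $C_2$ large and then $\rho\leq1/(16C_2)$ small, so that $\phi_2(y)=\nu\cdot y+C_2|y|^2$ is a Carleman weight for $g_2$ on $Z=\overline B_{4\rho}$ for every unit vector $\nu$. Take $\rho'$ from Lemma \ref{lem:halfball}. Let $|x|\leq\rho'/8$ with $x_m\geq0$. Put $W=W_{\rho'/2,\delta}$ and $\phi_1=-\phi_2-\kappa(\beta_{x'}+2\delta)$. If $\kappa$ is large, independently of $\nu$, $x$ and small $\delta$, then $\phi_1$ is a Carleman weight for $g_1$ on $W$. By \eqref{eq:barrier}, the inequality required in Lemma \ref{lem:comparison} holds as well, since points on the flat part of $\del W$ control themselves. As $\phi_2$ is convex, letting $\delta\to0$ gives $\phi_2(y)\leq\phi_2(x)+\kappa x_m$ for $y\in K(x)$. Taking $\nu$ in the direction of $y-x$, we obtain
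\begin{equation}\label{eq:cone}
|y-x|\leq2\kappa x_m,\qquad y\in K(x).
\end{equation}
Let $\cK$ be the set of limit points of $(y-(x',0))/x_m$ as $x\to0$ with $x_m>0$ and $y\in K(x)$. It is a nonempty compact subset of $\{w_m\geq0\}$. It remains to prove that $\cK=\{e_m\}$.

\emph{Step 2: contact points.} Call $(w,\nu)$ a \emph{contact} if $\cK$ lies in a closed ball $D$, $w\in\cK\cap\del D$, and $\nu$ is the outward unit normal of $D$ at $w$. Define the linear map $L\xi=(\xi',0)+\xi_mw$. We claim that $LL^T\nu$ is a multiple of $\nu$.

Suppose instead that its component $\nu^*$ orthogonal to $\nu$ is nonzero. In particular, $L^T\nu\neq0$. For $0<\delta\ll\delta_1\ll1$, let $q(\zeta)=-(\nu\cdot\zeta)(\nu^*\cdot\zeta)+\delta_1|\zeta|^2$ and
\[
\phi_2(\zeta)=\nu\cdot(\zeta-w)+\delta q(\zeta-w),\qquad \phi_1(\xi)=-\phi_2(L\xi)-\delta\delta_1|\xi-e_m|^2.
\]
The function $\phi_2$ is a Euclidean Carleman weight at $w$, and its Hessian is positive definite on $\nu^\perp$. The gradient of $\phi_1$ at $e_m$ is $-L^T\nu$. If $\xi_0=L^T\nu/|L^T\nu|$ and $\xi_1\perp\xi_0$ is a unit vector, then $\nu\cdot L\xi_1=0$, and so
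\[
-q(L\xi_0)-q(L\xi_1)-2\delta_1=|\nu^*|^2-O(\delta_1)>0.
\]
Thus $\phi_1$ is a Euclidean Carleman weight at $e_m$. Now let $|\xi-e_m|\leq1/2$ and $\zeta=(\xi',0)+\xi_mv$ with $v\in D$. Since $\zeta=L\xi+\xi_m(v-w)$, there are $c,C>0$ independent of $\delta$ such that
\begin{equation}\label{eq:strictmax}
\phi_1(\xi)+\phi_2(\zeta)\leq-c|v-w|^2+C\delta|v-w|(|v-w|+|\xi-e_m|)-\delta\delta_1|\xi-e_m|^2.
\end{equation}
This is negative unless $(\xi,\zeta)=(e_m,w)$.

Take $x_k\to0$ and $y_k\in K(x_k)$ that produce the limit point $w$, and use the coordinates $\xi$ given by $x=(x_k',0)+x_{k,m}\xi$. In these coordinates, $x_k=e_m$ and $y_k\to w$, and suitable constant multiples of $g_1$ and $g_2$ converge smoothly to the Euclidean metric. The graphs of $K$ over $|\xi-e_m|\leq1/2$ are compact and uniformly bounded, and all their limit points have the form considered in \eqref{eq:strictmax}. Hence every sequence of maximum points $(\xi_k,\zeta_k)$ of $\phi_1+\phi_2$ on these graphs converges to $(e_m,w)$. For large $k$, the point $\zeta_k$ is extreme in $K(\xi_k)$, because the Hessian of $\phi_2$ is positive definite on $\ker d\phi_2(\zeta_k)$. Also, $\del_\nu\phi_2>0$ on $K(\xi_k)$ if $\delta$ is small. This contradicts Lemma \ref{lem:touching} and proves the claim.

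\emph{Step 3: conclusion.} By taking a point of $\cK$ farthest from a distant centre, we see that the normals of contacts are dense in the unit sphere. At a contact, $\max_{v\in\cK}v\cdot\nu=w\cdot\nu$. The last entry of $LL^T\nu=|L^T\nu|^2\nu$ reads
\[
(w\cdot\nu)w_m=\bigl(|\nu'|^2+(w\cdot\nu)^2\bigr)\nu_m.
\]
Since $w_m\geq0$, we get $w\cdot\nu<0$ whenever $-1<\nu_m<0$. By density, $v\cdot\nu\leq0$ for all $v\in\cK$ and all $\nu\perp e_m$, so $\cK\subset\R e_m$. At every contact we now have $LL^T=\mathrm{diag}(1,\dots,1,w_m^2)$. If $0<|\nu_m|<1$, the claim forces $w_m=1$. Using both signs of $\nu_m$, we conclude that $\cK=\{e_m\}$.
\end{proof}

\section{An energy estimate on the sphere bundle}\label{sec:energy}

\subsection{Radius functions}

We dilate the problem by substituting $sx$ for $x$ and multiplying both operators by $s^2$, where $s>0$ is small, and we keep the same notation. Then $g_j^{ab}-\delta^{ab}$ and $A_j^a$ are $O(s)$ in $C^\infty(\overline B_{10})$. Put
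\[
t(x)=1-|x+e_m|^{-1},\qquad\Omega=\{x_m>-\tfrac14,\ t<\tfrac45\},\qquad\Omega_\tau=\{x_m\geq0,\ t\leq\tau\},
\]
for $0\leq\tau\leq3/4$. Let $\cE=P_1-P_2$, and let $\se(\tau)$ be the largest modulus of its coefficients on $\Omega_\tau$. These coefficients vanish for $x_m\leq0$, and $x_m\leq4\tau$ on $\Omega_\tau$. Hence
\begin{equation}\label{eq:flat}
\se(\tau)\leq C_l(s\tau)^l\qquad\text{for every }l.
\end{equation}
For $0<\vartheta<1$ and $l\geq0$, there are $l'$ and $C$, independent of $\tau$, such that
\begin{equation}\label{eq:interpolation}
\norm f_{C^l(\Omega_\tau)}\leq C\norm f_{L^2(\Omega_\tau)}^\vartheta\norm f_{C^{l'}(\Omega_\tau)}^{1-\vartheta}
\end{equation}
for all smooth $f$ vanishing for $x_m\leq0$. Indeed, for such $f$ we may replace $\Omega_\tau$ by the ball $|x+e_m|\leq(1-\tau)^{-1}$, whose radius is between $1$ and $4$.

Let $p\geq4$ and $0<\eps<1$. For $0<\eta\leq1/10$ and $0<\sigma\leq1$, define
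\[
\theta_\sigma(z)=\sigma+\tfrac12\bigl(z+\sqrt{z^2+\sigma^2}\bigr),\qquad r(t)=\eps\exp\Bigl(-p\int_{t-\eta}^1\frac{dz}{\theta_\sigma(z)}\Bigr).
\]
We also write $r=r(t(x))$ on $\Omega$. The function $\log r$ is increasing and concave in $t$. Since $\theta_\sigma(z)\geq\max(z,\sigma)$ and $0<\theta_\sigma'<1$, we have
\begin{equation}\label{eq:rbounds}
\eps(t-\eta)_+^p\leq r\leq\eps\min\{1,\theta_\sigma(t-\eta)^p\},
\end{equation}
and
\begin{equation}\label{eq:r0}
r\geq r_0:=\eps e^{-2p}\qquad\text{if }\sigma=1\text{ or }t\geq1/3.
\end{equation}
Moreover, $|\theta_\sigma^{(l)}|\leq C_l\theta_\sigma^{1-l}$ for $l\geq1$, and $r^{1/4}\leq\theta_\sigma(t-\eta)$. Therefore,
\begin{equation}\label{eq:rderivatives}
|\del^I\log r|\leq C_I\,r^{-|I|/4}\qquad\text{on }\Omega,\quad|I|\geq1.
\end{equation}
From now on, $N=m+4$.

\begin{lem}\label{lem:curvature}
There is $p=p(m)$ such that, for small $s$, all $\eps,\eta,\sigma$ and all $\gamma\geq2/(4N+m)$, the metrics $r^{-2\gamma}g_1$ and $r^{-2\gamma}g_2$ have sectional curvature at most $-r^{2\gamma}$ on $\Omega$.
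\end{lem}

\begin{proof}
For a two-plane $\Pi$, the conformal change formula is
\[
e^{2\psi}\sec_{e^{2\psi}g}(\Pi)=\sec_g(\Pi)-\tr_\Pi\nabla^2\psi-|(\nabla\psi)^\perp|^2,
\]
where $\perp$ denotes the component orthogonal to $\Pi$. The Euclidean Hessian of $-t$ has trace $|x+e_m|^{-3}$ on planes containing $\nabla t$. By compactness, there are $c,\kappa_0>0$ such that $\tr_\Pi\nabla^2(-t)+\kappa_0|(\nabla t)^\perp|^2\geq c$ on $\overline\Omega$, for all $\Pi$ and all $g$ close to the Euclidean metric. Take $\psi=-\gamma\log r$. It is a convex function of $t$ with derivative $-\kappa$, where $\kappa=\gamma p/\theta_\sigma(t-\eta)\geq\gamma p/3$. For large $p$, we have $\kappa\geq\kappa_0$, and the right-hand side above is at most $1-c\kappa\leq-1$.
\end{proof}

We fix this $p$ and put
\[
h=r^{-2}g_1,\qquad\mu=r^{3/4}.
\]
For the rest of this section, $\eps$ and $s$ are small, constants are independent of $\eps,s,\eta,\sigma$, and we assume that
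\begin{equation}\label{eq:apriori}
\se(\tau)\leq r(\tau)^N,\qquad0\leq\tau\leq3/4.
\end{equation}
By \eqref{eq:interpolation}, each derivative of the coefficients of $\cE$ is then $O(r^3)$ on $\Omega\cap\{t\leq3/4\}$.

\subsection{Geometry of the balls}\label{sec:balls}

Let $x_0$ be near $\Omega_{1/2}$. By \eqref{eq:rderivatives}, in the coordinates $(x-x_0)/r(x_0)^{1/4}$, the metric $\mu(x_0)^2h$ and its inverse are bounded in $C^\infty$ on a ball of fixed size. Rescaling gives the following facts, in which all norms and covariant derivatives are those of $h$.

The curvature tensor is $O(\mu^2)$, and its derivatives of positive order are $O(\mu^3)$. Normal coordinates $z\in T_x\Omega$ are defined for $|z|\leq c/\mu$, and $r$ is comparable to $r(x)$ in this region. On $|z|\leq2$, the coefficients of $h$ differ from the Euclidean ones by $O(\mu^2)$ in $C^\infty$, and their covariant derivatives of positive order with respect to $x$ are $O(\mu^3)$ in $C^\infty$. Finally, $z\mapsto(\exp_xz-x)/r(x)$ is $O(\mu)$-close in $C^2(|z|\leq2)$ to a linear isometry onto $(\R^m,g_1(x))$. In particular, the open unit ball $B_h(x)$ of $h$ is strictly convex in the Euclidean sense.

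\begin{lem}\label{lem:balls}
Let $x_0\in\Omega_{1/2}$. If $K(x)\subset\overline{B_h(x)}$ for all $x$ near $x_0$, then $K(x_0)\subset B_h(x_0)$.
\end{lem}

\begin{proof}
Suppose that $y_0\in K(x_0)$ and $d_h(x_0,y_0)=1$. Then $y_0$ is an extreme point of $K(x_0)$. Let $\gamma:[0,1]\to\Omega$ be the geodesic from $x_0$ to $y_0$, and use $\parallel$ and $\perp$ for components relative to $\dot\gamma$. By the second variation formula and Lemma \ref{lem:curvature}, the Hessian of $d_h$ at $(x_0,y_0)$ in the direction $(\xi_1,\xi_2)$ is at least
\[
\int_0^1\bigl(|\dot J^\perp|^2+r^2|J^\perp|^2\bigr)\geq4\kappa(|\xi_1^\perp|^2+|\xi_2^\perp|^2),\qquad\kappa=c\,r(x_0)^2.
\]
Here $J$ is the Jacobi field with end values $\xi_1$ and $\xi_2$.

Choose $\phi_1$ and $\phi_2$ vanishing at $x_0$ and $y_0$ respectively, with gradients $-\dot\gamma(0)$ and $\dot\gamma(1)$ and with Hessian $\kappa(2|\xi^\perp|^2-|\xi^\parallel|^2)$ at these points. Then $\phi_1(x)+\phi_2(y)\leq d_h(x,y)-1$ near $(x_0,y_0)$. Both Hessians have trace $\kappa$ on planes containing $\dot\gamma$. Since $r^{-2}g_2-h$ and its covariant derivative are $O(r^3)$, each $\phi_j$ is a Carleman weight for $g_j$ at its base point when $\eps$ is small.

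We take $\phi_2$ to be a quadratic polynomial in normal coordinates at $x_0$. If $y_0=\exp_{x_0}z_0$, then $\phi_2=z_0\cdot(z-z_0)+O(\mu^2)|z-z_0|^2$. Thus $\phi_2<0$ on $\overline{B_h(x_0)}\setminus\{y_0\}$, and $\del_e\phi_2>0$ on this ball for $e=\dot\gamma(0)$. The functions $\phi_1$ and $\phi_2$ have all three properties in Lemma \ref{lem:touching}, which is a contradiction.
\end{proof}

\subsection{The Pestov identity}

Consider the unit sphere bundle of a Riemannian manifold of dimension $m$, with fibres $S_x$ and the Liouville measure. For a function $a(x,v)$ on it, let $\nabla a$ be the full horizontal derivative, with components $\nabla_ia$ in an orthonormal frame. Repeated indices are summed, and repeated derivatives are covariant. We say that $a$ has degree $k$ if it is a spherical harmonic of degree $k$ on each fibre. The geodesic vector field splits as $v_i\nabla_i=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$.

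For compactly supported $a$ of degree $k$, the Pestov identity \cite[Proposition 3.4]{PSU} is
\begin{equation}\label{eq:pestov}
(2k+m)\norm{X_+a}^2=(2k+m-4)\norm{X_-a}^2+\norm{\nabla a}^2-\bigl(R(\nabla^{\mathrm v}a,v)v,\nabla^{\mathrm v}a\bigr).
\end{equation}
Here $R$ is the curvature tensor and $\nabla^{\mathrm v}$ is the gradient on $S_x$. In \cite{PSU}, the identity is written with the part of $\nabla a$ orthogonal to $v$, whose squared norm is $\norm{\nabla a}^2-\norm{X_+a}^2-\norm{X_-a}^2$.

Let $D_i^0$ be the operator on $S_x$ that sends the boundary value of a Euclidean harmonic function in the unit ball to that of its $i$th derivative. Let $b_i$ be its adjoint in $L^2(S_x)$, and put $\cB=b_i\nabla_i$. The $b_i$ are pseudodifferential operators of order one, they are parallel, and $b_ib_i=0$. If $q$ is a homogeneous harmonic polynomial of degree $k+1$, then $z_iq-|z|^2\del_iq/(2k+m)$ is harmonic. It follows that, in degree $k$,
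\[
\cB=(2k+m)X_+,\qquad\cB^*=-(2k+m-2)X_-.
\]
We now use the metric $h$, and we define
\[
\mathcal I(a)=\int_\Omega\bigl(\norm{\nabla a}_{H^{1/2}(S_x)}^2+r^2\norm a_{H^{3/2}(S_x)}^2\bigr)\,dV_h.
\]

\begin{lem}\label{lem:positive}
If $a$ is smooth and supported over $\Omega_{1/2}$, then $\norm{\cB a}^2-\norm{\cB^*a}^2\geq c\,\mathcal I(a)$.
\end{lem}

\begin{proof}
By orthogonality, we may assume that $a$ has degree $k$. Let $d=2k+m$. If $k\geq1$, then $d\geq4$, and \eqref{eq:pestov} and Lemma \ref{lem:curvature} give
\[
\norm{\cB a}^2-\norm{\cB^*a}^2\geq d\norm{\nabla a}^2+dk(k+m-2)\norm{ra}^2-4\norm{X_-a}^2.
\]
They also give $d\norm{X_+a}^2\geq\norm{\nabla a}^2$, and hence $\norm{X_-a}^2\leq(1-1/d)\norm{\nabla a}^2$. The estimate follows because $d-4(1-1/d)\geq d/4$.

If $k=0$, the left-hand side equals $m\norm{\nabla a}^2$. The weight $r^{2-m}$ is nonincreasing in $x_m$, and $a$ vanishes for $x_m\leq0$. Integration along vertical segments gives $\int r^{2-m}|a|^2\,dx\leq C\int r^{2-m}|\del_ma|^2\,dx$. Thus $\norm{ra}\leq C\norm{\nabla a}$.
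\end{proof}

\subsection{Traces on moving spheres}

Put $\tilde u_j=r^{(m-2)/2}u_j$ and $\tilde P_j=r^{(m+2)/2}P_jr^{-(m-2)/2}$. Let $\delta=s+\eps^{1/2}$, so that $sr+\mu^2\leq\delta r$, and write $\Box=\nabla_i\nabla_i$. By \eqref{eq:conformal} and \eqref{eq:rderivatives},
\begin{equation}\label{eq:tildeP}
\tilde P_1=-\Box+H_i\nabla_i+H_0,
\end{equation}
where the matrices $H_i$, $H_0$ and their derivatives are $O(\delta r)$. The coefficients of $\tilde P_1-\tilde P_2$ and their derivatives are $O(r^3)$. In particular, the Dirichlet problem for $\tilde P_2$ in $B_h(x)$ is uniquely solvable, with uniform estimates.

Define $\cT w(x,v)=w(\exp_xv)$ for $v\in S_x$. Then $\nabla_i\cT w=dw(J_i(1))$, where $J_i$ is the Jacobi field along $\tau\mapsto\exp_x\tau v$ whose initial value is the $i$th frame vector and whose initial derivative is zero. Let $D_i=D_i(x)$ be the operator on $S_x$ that solves the Dirichlet problem for $\tilde P_2$ in $B_h(x)$ and then differentiates along $J_i(1)$. Thus
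\begin{equation}\label{eq:trace}
\nabla_i\cT\tilde u_2=D_i\cT\tilde u_2\qquad\text{for all pairs }u.
\end{equation}
We write $O_k(w)$ for a family of pseudodifferential operators of order $k$ on the spheres $S_x$, each of whose seminorms is $O(w(x))$.

\begin{lem}\label{lem:D}
We have $D_i^*=b_i+Y_i+Z_i$, where $Y_i$ is scalar and
\[
Y_i=O_1(\mu^2),\qquad\nabla^lY_i=O_1(\mu^3)\quad(l\geq1),\qquad Z_i,\ \nabla Z_i=O_0(\delta r).
\]
\end{lem}

\begin{proof}
We use a standard fact about systems on the Euclidean unit ball that have scalar real principal part and coefficients $C^1$-close to those of the Laplacian. The map from the boundary value of a solution to that of its gradient is a classical pseudodifferential operator of order one. Its principal symbol involves only the leading coefficients, and the operator depends smoothly on the coefficients in $C^\infty$. Indeed, in the parametrix construction \cite[Chapter 7]{Tay}, \cite{LeeU}, each homogeneous term is a smooth function of finitely many derivatives of the coefficients. The remainder after finitely many terms is obtained by applying the Dirichlet inverse, which depends smoothly on the coefficients, to an explicit error that is smoothing of arbitrarily high order. Since bounded sets in $C^\infty$ are relatively compact, the resulting bounds are uniform for the operators at hand.

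Work in normal coordinates at $x$. By Section \ref{sec:balls}, the leading coefficients of $\tilde P_2$ and the fields $J_i(1)$ differ from their Euclidean values by $O(\mu^2)$, and their derivatives in $x$ are $O(\mu^3)$. By \eqref{eq:tildeP}, the other coefficients and their derivatives are $O(\delta r)$. Let $D_i'$ be the scalar operator defined like $D_i$, but with those other coefficients set to zero. Then $Y_i=(D_i'-D_i^0)^*$ and $Z_i=(D_i-D_i')^*$ have the stated properties.
\end{proof}

For a matrix-valued function $a$ and a vector-valued function $f$ on $S_x$, put $\langle a,f\rangle=\int_{S_x}af\,dv$. The operators $D_i^*$ act on the rows of $a$. By \eqref{eq:tildeP} and \eqref{eq:trace}, every pair satisfies
\begin{equation}\label{eq:L}
\tilde P_1\langle a,\cT\tilde u_2\rangle=-\langle La,\cT\tilde u_2\rangle,\qquad L=(\nabla_i+D_i^*)(\nabla_i+D_i^*)-H_i(\nabla_i+D_i^*)-H_0.
\end{equation}

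\begin{prop}\label{prop:energy}
If $\eps$ and $s$ are small enough and \eqref{eq:apriori} holds, then $\mathcal I(a)\leq C\norm{La}^2$ for all smooth $a$ supported over $\Omega_{1/2}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:D} and $b_ib_i=0$, we have $L=L_0+O_0(\delta r)\nabla+O_1(\delta r)$, where
\[
L_0=\Box+2\cB+W,\qquad W=2Y_i\nabla_i+b_iY_i+Y_ib_i+Y_iY_i.
\]
Hence $\norm{(L-L_0)a}^2\leq C\delta^2\mathcal I(a)$. For the scalar operator $L_0$, we use
\[
\norm{L_0a}^2\geq([L_0^*,L_0]a,a)=4(\norm{\cB a}^2-\norm{\cB^*a}^2)+(\mathcal Ra,a),
\]
where $\mathcal R$ collects the remaining commutators.

Both $W$ and $W^*$ have the form $O_1(\mu^2)\nabla+O_2(\mu^2)$, and the covariant derivatives of their coefficients satisfy the same bounds with $\mu^3$ in place of $\mu^2$. The commutator of scalar operators of orders $k$ and $l$ on $S_x$ has order $k+l-1$. The curvature bounds give $[\nabla_i,\nabla_j]=O_1(\mu^2)$ and $[\Box,\nabla_i]=O_1(\mu^2)\nabla+O_1(\mu^3)$. Consequently,
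\begin{align*}
[\Box,\cB]&=O_2(\mu^2)\nabla+O_2(\mu^3),\\
[\Box,W]&=O_1(\mu^3)\nabla^2+O_2(\mu^3)\nabla+O_2(\mu^3),\\
[\cB^*,W],\ [W^*,W]&=O_1(\mu^2)\nabla^2+O_2(\mu^2)\nabla+O_3(\mu^3).
\end{align*}
In each case, the derivative of the coefficient of $\nabla^2$ is $O_1(\mu^3)$. The operator $\mathcal R$ is a linear combination of these commutators and their adjoints. After one integration by parts in the terms with $\nabla^2$, we get
\[
|(\mathcal Ra,a)|\leq C\int_\Omega\bigl(\mu^2\norm{\nabla a}_{H^{1/2}}^2+\mu^2\norm{\nabla a}_{H^{1/2}}\norm a_{H^{3/2}}+\mu^3\norm a_{H^{3/2}}^2\bigr)\,dV_h.
\]
Since $\mu^2\leq\eps^{1/2}r$ and $\mu^3\leq\eps^{1/4}r^2$, this is at most $C\eps^{1/4}\mathcal I(a)$. Lemma \ref{lem:positive} allows us to absorb both errors.
\end{proof}

\section{Local continuation}\label{sec:local}

\subsection{A uniform bound on the density}

We fix $\eps$ so small that the results of Section \ref{sec:energy} hold for all small $s$. By Proposition \ref{prop:small} and \eqref{eq:flat}, we can then fix $s$ so small that
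\begin{gather}
|y-x|<r_0/8\qquad\text{for }x\in\Omega,\ y\in K(x),\label{eq:s1}\\
\se(\tau)\leq\tfrac12\min\{r_0,\eps(\tau/2)^p\}^N\qquad\text{for }0\leq\tau\leq3/4.\label{eq:s2}
\end{gather}
Section \ref{sec:expansion} imposes further smallness conditions on $s$, which do not involve $\eta$ or $\sigma$. From now on, constants may depend on $\eps$ and $s$, but never on $\eta$ or $\sigma$. We call $(\eta,\sigma)$ \emph{admissible} if
\[
K(x)\subset B_h(x)\quad\text{for }x\in\Omega_{1/2},\qquad\se(\tau)<r(\tau)^N\quad\text{for }0\leq\tau\leq3/4.
\]
We also fix a smooth cutoff $\chi=\chi(t)$, equal to $1$ for $t\leq1/3$ and to $0$ for $t\geq5/12$.

\begin{prop}\label{prop:density}
For each admissible $(\eta,\sigma)$, there is a function $\mathsf a\geq0$ with $\norm{\mathsf a}_{L^2(\Omega_{1/3})}\leq C$ such that
\[
|u_1(x)-u_2(x)|\leq\mathsf a(x)\sup_{B_h(x)}|u_2|,\qquad x\in\Omega_{1/3},\ u\in\cS.
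\]
\end{prop}

\begin{proof}
Let $x_0\in\Omega_{1/2}$, and let $Z\subset B_h(x_0)$ be a compact convex neighbourhood of $K(x_0)$. By (H3), the map $\tilde u_2\mapsto\tilde u_1$ extends to a continuous linear map $T$ from solutions of $\tilde P_2w=0$ near $Z$, with the supremum norm on $Z$, to solutions of $\tilde P_1w=0$ on a fixed neighbourhood of $x_0$. Let $\Pi_x(y,v)$ be the Poisson kernel of $\tilde P_2$ in $B_h(x)$. For $x$ near $x_0$, put
\[
a(x,v)=\bigl(T\Pi_x(\cdot,v)\bigr)(x)-\Pi_x(x,v).
\]
This function is smooth, and $\tilde u_1-\tilde u_2=\langle a,\cT\tilde u_2\rangle$ for all pairs. By (H3) applied to $\overline{B_h(x)}$, the traces $\cT\tilde u_2(x,\cdot)$ are dense in $L^2(S_x)$. Hence the local definitions of $a$ agree, and $a=0$ for $x_m\leq0$. Thus $\chi a$ is smooth and supported over $\Omega_{1/2}$.

By \eqref{eq:L},
\[
\langle L(\chi a),\cT\tilde u_2\rangle=\chi(\tilde P_1-\tilde P_2)\tilde u_2-[\tilde P_1,\chi](\tilde u_1-\tilde u_2).
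\]
By interior estimates, the first term on the right is at most $Cr^N\norm{\cT\tilde u_2}_{L^2(S_x)}$. The second is supported where $r\geq r_0$. By \eqref{eq:s1}, compactness and interior estimates, it is at most
\[
C\sup_{|y-x|\leq r_0/4}|u_2(y)|\leq C\norm{\cT\tilde u_2}_{L^2(S_x)}.
\]
Density of the traces now gives $\norm{L(\chi a)}_{L^2(S_x)}\leq Cr^N$. Since $dV_h$ is comparable to $r^{-m}dx$ and $2N\geq m$, Proposition \ref{prop:energy} yields
\[
\int_{\Omega_{1/3}}r^{2-m}\norm a_{L^2(S_x)}^2\,dx\leq C.
\]
As $r^{2-m}\geq1$ and $r$ is comparable to $r(x)$ on $B_h(x)$, we may take $\mathsf a(x)=C\norm a_{L^2(S_x)}$.
\end{proof}

\subsection{Expansion to high order}\label{sec:expansion}

Let $f$ be a smooth function or tensor that is independent of $(\eta,\sigma)$ and vanishes for $x_m\leq0$. For $\alpha>1$, we write $f\prec r^\alpha$ if, for every $\alpha'<\alpha$, each derivative of $f$ of order $\geq0$ is $O(r^{\alpha'})$ on $\Omega_{1/2}$, uniformly over admissible $(\eta,\sigma)$. For a differential operator, this notation refers to its coefficients. By \eqref{eq:interpolation}, \eqref{eq:r0} and the monotonicity of $r$,
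\begin{equation}\label{eq:criterion}
\text{if }\norm{r^{-\alpha'}f}_{L^2(\Omega_{1/3})}\leq C_{\alpha'}\text{ for all }1\leq\alpha'<\alpha,\text{ then }f\prec r^\alpha.
\end{equation}
In particular, $\cE\prec r^N$. We will double this exponent.

In this subsection, $\nabla$ is the Levi-Civita connection of $g_2$, acting entrywise. We write $P_2=\Delta_{g_2}+A\cdot\nabla$, where $A=O(s)$. For a trace-free symmetric contravariant tensor $a$ with values in $n\times n$ matrices, let $\mathcal Da$ be the trace-free symmetric part of $2\nabla a-[A,a]$. Here traces are taken over the tensor indices.

\begin{lem}\label{lem:killing}
Let $a$ be such a tensor of rank $1\leq k\leq2N$, vanishing for $x_m\leq0$. If $\mathcal Da\prec r^\alpha$, then $a\prec r^\alpha$.
\end{lem}

\begin{proof}
Trace-free symmetric tensors of rank $k$ correspond to functions of degree $k$ on the sphere bundle, and $X_+$ corresponds to the trace-free symmetrised derivative. If we view a contravariant tensor as a polynomial in the covector $\xi$, then $X_+$ is the Poisson bracket with $|\xi|^2/2$, taken modulo $|\xi|^2$. Replacing $g_2$ by $r^{-2\gamma}g_2$ therefore multiplies $X_+$ by $r^{2\gamma}$.

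Let $1\leq\alpha'<\alpha$ and $\gamma=2\alpha'/(2k+m-2)$. Apply \eqref{eq:pestov} to $\chi a$ in the metric $r^{-2\gamma}g_2$, and keep only the curvature term on the right. By Lemma \ref{lem:curvature}, we obtain, in terms of $g_2$,
\[
\norm{r^{-\alpha'}\chi a}_{L^2}\leq C_m\norm{r^{-\alpha'}X_+(\chi a)}_{L^2},
\]
where $C_m$ depends only on $m$. For small $s$, we may replace $X_+$ by $\mathcal D$ and absorb the commutator. The right-hand side is then bounded, because $r\geq r_0$ on $\supp d\chi$. We conclude by \eqref{eq:criterion}.
\end{proof}

Call an operator \emph{reduced} if it has the form $\sum_ka_k\cdot\nabla^k$, with tensors $a_k$ as above. By (H1), $\cE$ is reduced, and its second order coefficient is scalar. Let $\mathrm j^lw(x)$ be the list of the trace-free symmetric parts of $\nabla^kw(x)$ for $k\leq l$. Every homogeneous polynomial is uniquely the sum of a harmonic polynomial and a multiple of $|z|^2$. Induction on the degree gives three consequences. Every operator of order $l$ acts on solutions of $P_2w=0$ as a reduced operator of order at most $l$. A solution with $\mathrm j^lw(x)=0$ vanishes at $x$ together with its derivatives of order at most $l$. Finally, $\mathrm j^lw(0)$ can be prescribed freely for formal solutions at $0$.

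By Borel's lemma and (H3) with $K=\{0\}$, for each $l$ there are pairs $u^i$ such that the vectors $\mathrm j^lu_2^i$ form a basis at $0$. We choose these pairs for $l=2N$ and $l=2N+1$ before dilating. For small $s$, they give bases at every point of $\overline B_{10}$, and the functions in (H2) have independent differentials there. Using the pairs for $l=2N$, define the reduced operator
\[
Q=\sum_{k=0}^{2N}a_k\cdot\nabla^k\qquad\text{by}\qquad Qu_2^i=u_1^i-u_2^i\quad\text{for all }i.
\]
Its coefficients are smooth and vanish for $x_m\leq0$.

\begin{lem}\label{lem:remainder}
For each pair $u$, the remainder $R_u=u_1-u_2-Qu_2$ satisfies $R_u\prec r^{2N}$.
\end{lem}

\begin{proof}
For $x\in\Omega_{1/3}$, choose bounded constants $c_i$ such that the pair $v=u-\sum_ic_iu^i$ has $\mathrm j^{2N}v_2(x)=0$. Then $R_u(x)=v_1(x)-v_2(x)$, and $|v_2|\leq Cr^{2N+1}$ on $B_h(x)$. Proposition \ref{prop:density} gives $|R_u|\leq C\mathsf a\,r^{2N+1}$, and \eqref{eq:criterion} applies.
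\end{proof}

\begin{prop}\label{prop:improvement}
We have $\cE\prec r^{2N}$.
\end{prop}

\begin{proof}
We show that, for $1<\alpha\leq2N$,
\begin{equation}\label{eq:step}
\cE Q\prec r^\alpha\quad\Longrightarrow\quad Q\prec r^\alpha\text{ and }\cE\prec r^\alpha.
\end{equation}
This suffices. Indeed, $\cE Q\prec r^N$, so $Q\prec r^N$ by \eqref{eq:step}. Then $\cE Q\prec r^{2N}$, and we apply \eqref{eq:step} again.

Assume $\cE Q\prec r^\alpha$. For each pair, the equation $P_1u_1=0$ and Lemma \ref{lem:remainder} give
\[
(\cE+P_2Q)u_2=-\cE Qu_2-P_1R_u\prec r^\alpha.
\]
Using the basis for $l=2N+1$, we see that the reduced form of $\cE+P_2Q$ is $\prec r^\alpha$. Up to an operator of order $k$,
\[
P_2(a_k\cdot\nabla^k)=(a_k\cdot\nabla^k)P_2-(2\nabla a_k-[A,a_k])\cdot\nabla^{k+1}.
\]
Hence the coefficient of order $k+1$ in the reduced form of $P_2Q$ is $-\mathcal Da_k$, plus a linear differential expression in $a_{k+1},\dots,a_{2N}$. The operator $\cE$ does not contribute to this order if $k\geq2$. Descending induction with Lemma \ref{lem:killing} gives $a_k\prec r^\alpha$ for $k\geq2$.

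Write $a_1=a_1'+\xi\id$, where $\xi$ is a vector field and $a_1'$ has zero matrix trace. The operator $\mathcal D$ respects this splitting, and the second order coefficient of $\cE$ is scalar. The equation of order two therefore gives $\mathcal Da_1'\prec r^\alpha$, and so $a_1'\prec r^\alpha$.

It remains to use (H2). For a constant pair $u=(e,e)$, we have $a_0e=-R_u$, so $a_0\prec r^\alpha$. The first entry of $Qz_2^a=z_1^a-z_2^a-R_{z^a}$ is also $\prec r^\alpha$. Up to terms already estimated, it is the derivative along $\xi$ of the $a$th coordinate function in (H2). Thus $\xi\prec r^\alpha$, and so $Q\prec r^\alpha$. Since $\cE$ is reduced, it follows that $\cE\prec r^\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

By Proposition \ref{prop:improvement}, there is $r_*>0$ such that, for all admissible $(\eta,\sigma)$,
\begin{equation}\label{eq:gain}
\se(\tau)\leq\frac{r(\tau)^{N+1}}{2r_*},\qquad0\leq\tau\leq1/2.
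\end{equation}
Fix $\eta\in(0,1/10]$ so small that $\se(2\eta)\leq r_*^N/2$. We claim that, if $(\eta,\sigma)$ is admissible, then
\begin{equation}\label{eq:half}
\se(\tau)\leq\tfrac12r(\tau)^N,\qquad0\leq\tau\leq3/4.
\end{equation}
For $\tau\geq2\eta$, this follows from \eqref{eq:rbounds} and \eqref{eq:s2}. For $\tau\leq2\eta$, it follows from \eqref{eq:gain} if $r(\tau)\leq r_*$, and from the choice of $\eta$ otherwise.

Consider the set of $\sigma\in(0,1]$ for which $(\eta,\sigma)$ is admissible. It contains $1$, by \eqref{eq:r0}, \eqref{eq:s1} and \eqref{eq:s2}. It is open, because the graph of $K$ over $\Omega_{1/2}$ is compact. At a limit point $\sigma>0$, the bound \eqref{eq:half} still holds, and $K(x)\subset\overline{B_h(x)}$ on $\Omega_{1/2}$. We then have $K(x)\subset B_h(x)$, by \eqref{eq:s1} where $t\geq1/3$ and by Lemma \ref{lem:balls} where $t<1/3$. So the set is also closed, and it is all of $(0,1]$.

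By \eqref{eq:rbounds}, $r(\eta)\to0$ as $\sigma\to0$. Hence $\se(\eta)=0$. Thus $P_1=P_2$ in the ball $|x+e_m|<(1-\eta)^{-1}$, which contains $0$. By unique continuation, $u_1=u_2$ in that ball for all pairs. \qed

\section{Calderón problem at any fixed frequency}\label{sec:global}

We return to the setting of Theorem \ref{thm:main} and assume that $\CD(P_1)=\CD(P_2)$. We regard the bundles as real bundles of rank $n$. This loses nothing, since a real isomorphism that intertwines two complex connections and is complex linear at one point is complex linear everywhere.

\subsection{Boundary determination}

We use the symbol calculation of Lee and Uhlmann \cite{LeeU}, in its form for systems \cite[Section 3]{Cek20}, with a conformal normalisation of the kind used in \cite{DKSU,LLS22}.

\begin{lem}\label{lem:boundary}
The metrics $g_1$ and $g_2$ induce the same metric on $\Gamma$. Near any point of $\Gamma$, there are collar coordinates $(x',t)$ on $M_j$ and trivialisations of $E_j$, agreeing on $\Gamma$, and there are positive functions $\kappa_j\in C^\infty(M_j)$, with the following properties. The coefficients of $\kappa_1P_1$ and $\kappa_2P_2$ have the same Taylor series at $t=0$, and the two covariant normal derivatives have the same expression at $t=0$.
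\end{lem}

\begin{proof}
The Dirichlet problem is Fredholm. A generalised inverse defines a DN map, which is a classical pseudodifferential operator. Equality of the Cauchy data means that the two maps differ on $\Gamma$ by an operator of finite rank, so their full symbols agree there. The principal symbol gives the first assertion.

On each manifold, solve $\mathrm{div}(|dt|^{m-2}\,\mathrm{grad}\,t)=0$ to infinite order at the boundary, with $t=0$ and $\del_\nu t=-1$ there. This is possible by Borel's lemma, since the boundary is noncharacteristic. In the metric $|dt|^2g_j$, the function $t$ is the distance to the boundary, and its Laplacian vanishes to infinite order. In boundary normal coordinates this metric is $dt^2+\gamma_j(t)$, and $\del_t\det\gamma_j$ vanishes to infinite order at $t=0$. Take $\kappa_j=|dt|^{-2}$ near the boundary. Solving a linear ODE in $t$, we extend a common frame on $\Gamma$ to a frame in which
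\[
\kappa_jP_j=-\del_t^2+Q_j(t),\qquad\nabla_{j,\nu}=-\del_t+\beta_j(x')\quad\text{at }t=0,
\]
where $Q_j(t)$ is tangential.

The factorisation in \cite{LeeU,Cek20} gives smooth families $\mathcal N_j(t)$ of classical tangential operators, with principal symbol $|\xi|_{\gamma_j(t)}$, such that $\mathcal N_j^2-\del_t\mathcal N_j=Q_j$ and the DN map is $\mathcal N_j(0)+\beta_j$, both modulo smoothing operators. At the level of symbols, $Z=\mathcal N_1-\mathcal N_2$ therefore satisfies
\[
\mathcal N_1Z+Z\mathcal N_2-\del_tZ=Q_1-Q_2,\qquad Z(0)=\beta_2-\beta_1.
\]
Expand all symbols in powers of $t$ and in homogeneous terms. Give the weight $l-i$ to $t^i$ times a term of degree $l$ in $\xi$. Suppose that the expansion of $Z$ is nonzero. Its part $z$ of highest weight has weight $1-k$ for some $k\geq1$, and it is a polynomial in $t$. Then $Q_1-Q_2$ has no terms of weight greater than $2-k$, and
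\[
(2|\xi|-\del_t)z=t^kq_2+t^{k-1}q_1+t^{k-2}q_0.
\]
Here $|\xi|=|\xi|_{\gamma_j(0)}$, each $q_l$ is a homogeneous polynomial of degree $l$ in $\xi$, and $q_0$ is absent if $k=1$. Integration against $e^{-2t|\xi|}$ over $t>0$ gives
\[
z|_{t=0}=\frac{k!\,q_2}{(2|\xi|)^{k+1}}+\frac{(k-1)!\,q_1}{(2|\xi|)^k}+\frac{(k-2)!\,q_0}{(2|\xi|)^{k-1}}.
\]
The left-hand side is zero if $k\geq2$, and it is independent of $\xi$ if $k=1$. By parity, $q_1=0$ and $q_2$ is a multiple of $|\xi|^2$. But $\gamma_1^{-1}-\gamma_2^{-1}=t^kq_2+O(t^{k+1})$ and the determinants agree to infinite order, so $q_2$ is trace-free. Hence $q_2=0$, then $q_0=0$, and finally $z=0$. This contradiction shows that the expansion of $Z$ vanishes. So does that of $Q_1-Q_2$, and $\beta_1=\beta_2$.
\end{proof}

\subsection{Sources in a common cap}

In the coordinates of Lemma \ref{lem:boundary}, choose a small smooth function $\varrho(x')\geq0$ such that $\Gamma_0=\{\varrho>0\}$ is a ball compactly contained in the chart. Attach the cap $O=\{-\varrho(x')<t<0\}$ to both manifolds. This gives smooth compact manifolds $\wM_j=M_j\cup\overline O$, to which the bundles extend trivially. By Lemma \ref{lem:boundary}, the operators $\kappa_jP_j$ extend to smooth operators $\wP_j$ of Laplace type that agree on $O$. Let $\hat g_j$ be their metrics.

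We may assume that both Dirichlet problems on $\wM_j$ are uniquely solvable. Indeed, they have index zero. Suppose that $u$ and $v$ are nonzero elements of the Dirichlet kernels of $\wP_j$ and $\wP_j^*$. By unique continuation, there is a point of $O$ where neither vanishes, so $(Wu,v)\neq0$ for some matrix potential $W\in C_c^\infty(O)$. Add a small nonzero multiple of $W$ to both operators. By first order perturbation theory, this lowers the dimension of the kernel of $\wP_j$, and it does not increase that of the other operator. After finitely many steps, both kernels are zero.

Let $G_j$ be the Dirichlet inverses, fix a ball $O_0\Subset O$, and set
\[
\cS=\{(G_1f,G_2f):f\in C_c^\infty(O_0;\R^n)\}.
\]

\begin{lem}\label{lem:cap}
If $u\in\cS$, then $u_1=u_2$ on $O$, and $u_1$ and $u_2$ have the same Cauchy data on $\Gamma$.
\end{lem}

\begin{proof}
The boundary value of $u_1|_{M_1}$ is supported in $\overline\Gamma_0$. By hypothesis, there is a solution of $P_2v=0$ on $M_2$ with the same Cauchy data on $\Gamma$ and with $v=0$ on $\del M_2\setminus\Gamma$. By Lemma \ref{lem:boundary}, $v$ and $u_1$ have the same Taylor series at $t=0$. Gluing $v$ to $u_1|_{\overline O}$ gives a smooth solution of the Dirichlet problem that defines $u_2$.
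\end{proof}

The next lemma is a version of the approximation theorem of Lax and Malgrange \cite{Lax,Mal}.

\begin{lem}\label{lem:runge}
Let $K\subset\wM_j$ be compact, with $\wM_j^{\intr}\setminus K$ connected and $O_0\not\subset K$. Let $v$ be a smooth section vanishing on $\del\wM_j$ such that $\wP_jv$ vanishes to infinite order on $K$. Then $v$ can be approximated by sections $u_j$, $u\in\cS$, uniformly on $K$ together with any finite number of derivatives.
\end{lem}

\begin{proof}
Let $\ell$ be a functional that is continuous for such a seminorm and annihilates every $u_j$. The distribution $\ell\circ G_j$ solves the transposed equation in $\wM_j^{\intr}\setminus K$ and vanishes in $O_0$. It therefore vanishes in $\wM_j^{\intr}\setminus K$. By approximation in $L^2$ and elliptic regularity near $K$, it annihilates all smooth sections that vanish near $K$. Hence it annihilates their limits in $C^\infty$, which include $\wP_jv$. Thus $\ell(v)=0$, and the Hahn--Banach theorem completes the proof.
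\end{proof}

In particular, finite jets of formal solutions at finitely many points are attained by the sections $u_j$, provided that the formal solutions have zero Dirichlet data at boundary points. Let $\rho_j$ be a boundary defining function of $\wM_j$, and put $\hat u_j=u_j/\rho_j$, which is smooth up to the boundary. The Cauchy data of a formal solution are arbitrary. Hence the values of $\hat u_j$ at any two distinct points can be prescribed independently. We can also prescribe its first derivatives at an interior point and its tangential first derivatives at a boundary point. It follows that
\[
\cS_j(x)=\{u\in\cS:\hat u_j(x)=0\},\qquad x\in\wM_j,
\]
has codimension $n$ and determines $x$.

\subsection{Matching points}

Consider the open set of points in $\wM_1^{\intr}$ near which there are a local diffeomorphism $F$ into $\wM_2^{\intr}$ and a bundle isomorphism $\Psi$ covering $F$ such that
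\begin{equation}\label{eq:match}
u_2\circ F=\Psi u_1\qquad\text{for all }u\in\cS.
\end{equation}
Let $\cU$ be its component containing $O$. Since $\cS_1(x)=\cS_2(F(x))$, the maps $F$ and $\Psi$ are unique. They are therefore defined on all of $\cU$, they equal the identity over $O$, and $F$ is injective.

At a point of $\cU\setminus O$, the two-jets of the sections $u_1$ fill the kernel of $\wP_1$, and they are annihilated by $\Psi^*\wP_2$. So $\Psi^*\wP_2$ is a matrix multiple of $\wP_1$. Comparing principal symbols, we find
\begin{equation}\label{eq:intertwine}
\Psi^*\wP_2=\kappa\wP_1\qquad\text{on }\cU
\end{equation}
for a positive scalar function $\kappa$. In particular, $F$ is conformal. We also have
\begin{equation}\label{eq:green}
G_1(\kappa^{-1}\Psi^*f)=\Psi^*G_2f\quad\text{on }\cU,\qquad f\in C_c^\infty(F(\cU)).
\end{equation}
To see this, evaluate the difference of the two sides at a fixed point of $\cU$. The result is a distribution in $f$ that annihilates $\wP_2C_c^\infty(F(\cU))$ and vanishes on $O_0$. It is zero by unique continuation.

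\begin{lem}\label{lem:limits}
The map $F$ extends to a continuous injection on the closure of $\cU$ in $\wM_1$, with $\cS_1(x)=\cS_2(F(x))$. The extension sends interior points to interior points and boundary points to boundary points.
\end{lem}

\begin{proof}
Suppose that $x_k\in\cU$, $x_k\to p_1$ and $F(x_k)\to p_2$. For a generic choice of $u^1,\dots,u^n\in\cS$, the sections $\hat u_j^i$ form a frame near $p_j$ for both $j=1$ and $j=2$. Given $u\in\cS$, let $w_j$ be the $\R^n$-valued function that represents $\hat u_j$ in this frame. By \eqref{eq:match}, $w_1=w_2\circ F$ wherever both sides are defined. Hence $w_1(p_1)=w_2(p_2)$, and so $\cS_1(p_1)=\cS_2(p_2)$. Each of $p_1$ and $p_2$ thus determines the other. By compactness, $F$ has a continuous injective extension.

Choose $u$ with $dw_j(p_j)\neq0$ for both $j$. As $F$ is conformal, it is an isometry on $\cU$ near $p_1$ between the metrics
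\begin{equation}\label{eq:isometry}
|dw_1|^2_{\hat g_1}\hat g_1\qquad\text{and}\qquad|dw_2|^2_{\hat g_2}\hat g_2,
\end{equation}
which are smooth and nondegenerate near $p_1$ and $p_2$. A subsequence of $dF(x_k)$ therefore converges to a linear isomorphism $S$, and
\begin{equation}\label{eq:S}
dw_1(p_1)=dw_2(p_2)\circ S\qquad\text{for all }u\in\cS.
\end{equation}
If $p_j$ is an interior point, the differentials $dw_j(p_j)$ have no common kernel. If it is a boundary point, let $U_j$ be the matrix with columns $u_j^i$. On the boundary, $U_j=0$ and $\del_\nu U_j$ is invertible. The equations $\wP_jU_j=0$ and $\wP_j(U_jw_j)=0$ give $(\del_\nu U_j)\del_\nu w_j=0$ there. So the normal vector lies in the kernel of every $dw_j(p_j)$. By \eqref{eq:S}, $p_1$ and $p_2$ are of the same type.
\end{proof}

\begin{prop}\label{prop:global}
We have $\cU=\wM_1^{\intr}$. The maps $F$ and $\Psi$ extend to a diffeomorphism $\wM_1\to\wM_2$ and a smooth bundle isomorphism covering it.
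\end{prop}

\begin{proof}
If $\cU\neq\wM_1^{\intr}$, some coordinate ball contained in $\cU$ has on its boundary a point $p_1\in\wM_1^{\intr}\setminus\cU$. By Lemma \ref{lem:limits}, $p_2=F(p_1)$ is an interior point, and neither point lies in $O$. Trivialise the bundles near $p_j$ by the solutions $u_j^i$ from the preceding proof. Then $\wP_j$ has no term of order zero, and $u_j$ is represented by $w_j$.

Choose $z^1,\dots,z^m\in\cS$ such that the first entries of $z_1^a$ are coordinates at $p_1$. By \eqref{eq:S}, the first entries of $z_2^a$ are coordinates at $p_2$. In these coordinates and frames, $F$ and $\Psi$ are the identity on $\cU$ near $p_1$. After a common change of coordinates, we have $p_1=p_2=0$, the metric $\hat g_2(0)$ is Euclidean, and $X^-\subset\cU$ for a small ball $X$ that avoids $O_0$ in both manifolds. Multiply $\wP_1$ by the positive function that makes the difference of the inverse metrics trace-free. Now (H1) follows from \eqref{eq:intertwine}, (H2) holds by construction, (H3) follows from Lemma \ref{lem:runge}, and (H4) follows from \eqref{eq:green}. Theorem \ref{thm:local} shows that \eqref{eq:match} holds near $p_1$. Hence $p_1\in\cU$, which is a contradiction.

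By Lemma \ref{lem:limits}, $F(\cU)$ is open and closed in $\wM_2^{\intr}$, so $F:\wM_1\to\wM_2$ is a homeomorphism. Near a boundary point, it is an isometry of the metrics \eqref{eq:isometry} in the interior. It preserves the distance to the boundary, and so it has the form $(x',t)\mapsto(f(x'),t)$ in their boundary normal coordinates. Since $F$ is a diffeomorphism for $t>0$, it is one up to the boundary. Finally, the identity $\Psi\hat u_1^i=\rho_1^{-1}(\rho_2\circ F)\,\hat u_2^i\circ F$ shows that $\Psi$ is smooth and invertible up to the boundary.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The maps $F$ and $\Psi$ in Proposition \ref{prop:global} are the identity over $\overline O$. Hence $F$ restricts to a diffeomorphism $M_1\to M_2$, and both maps are the identity over $\overline\Gamma_0$. By \eqref{eq:intertwine}, there is $\omega\in C^\infty(M_1)$ with
\[
F^*g_2=e^{2\omega}g_1,\qquad\Psi^*P_2=e^{-2\omega}P_1.
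\]
For $x\in\Gamma\setminus\overline\Gamma_0$, the vector $\hat u_j(x)$ is a nonzero multiple of $\nabla_{j,\nu}u_j(x)$. Lemma \ref{lem:cap} gives $\cS_1(x)=\cS_2(x)$, so $F(x)=x$. Thus $F=\id$ on $\Gamma$. By Lemma \ref{lem:boundary}, $\omega=0$ on $\Gamma$, and $dF$ preserves the unit normal there. Differentiating \eqref{eq:match} in the normal direction shows that $\Psi=\id$ over $\Gamma\setminus\overline\Gamma_0$ as well.

Put $\Phi=c\Psi$, where $c=e^{(m-2)\omega/2}$. Then $\Phi^*P_2=e^{-2\omega}c^{-1}P_1c$. An operator of Laplace type determines its connection and its potential, so \eqref{eq:gauge} follows from \eqref{eq:conformal}.

Whenever \eqref{eq:gauge} holds with $F=\id$, $\Phi=\id$ and $\omega=0$ on $\Gamma$, the substitution $u\mapsto c\,\Phi^*u$ gives
\[
\CD(P_1)=\{(f,f'+(\del_\nu c)f):(f,f')\in\CD(P_2)\}.
\]
If $\del_\nu c=0$ on $\Gamma$, the Cauchy data agree, which proves the converse assertion of the theorem. If the Cauchy data agree, then $(0,(\del_\nu c)f)\in\CD(P_1)$ for all $f$ in a subspace of finite codimension in $C_c^\infty(\Gamma;E_1)$. The Dirichlet kernel of $P_1$ has finite dimension, so multiplication by $\del_\nu c$ has finite rank. Hence $\del_\nu c=0$ on $\Gamma$. \qed

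\subsection{Proofs of Theorem \ref{thm:connections} and the corollaries}

\begin{proof}[Proof of Corollary \ref{coro:gauge}]
In (a), $F$ is a conformal diffeomorphism of $(M,g)$ that fixes $\Gamma$ pointwise. If $m=2$, then $F=\id$ by the identity theorem in isothermal coordinates. If $m\geq3$, the transformation laws of the Levi-Civita connection and the Schouten tensor express $\nabla dF$ and $\nabla^2\omega$ in terms of $(F,dF,\omega,d\omega)$. This quadruple thus solves an ODE along every curve. It agrees on $\Gamma$ with the quadruple of the identity map, so $F=\id$ and $\omega=0$.

In (b), the last equation in \eqref{eq:gauge} reads $\Delta_{g_1}c=\lambda^2c\,(1-e^{2\omega})$. If $m=2$, then $c=1$, and $\lambda\neq0$ gives $\omega=0$. If $m\geq3$, the right-hand side is a smooth multiple of $c-1$. The function $c-1$ has zero Cauchy data on $\Gamma$, so it vanishes by unique continuation.
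\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:connections}]
If the data agree, Corollary \ref{coro:gauge}(a) gives an automorphism $\Phi$ of $E$ with $\Phi^*\nabla_2=\nabla_1$ and $\Phi|_\Gamma=\id$. It intertwines the two parallel transports, which are unitary. Since $M$ is connected, $\Phi$ is unitary everywhere. The converse is part of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:products}]
On $M\times\C^2$ with the trivial connection, take
\[
V_1=\begin{pmatrix}q_1&0\\0&q_2\end{pmatrix},\qquad V_2=\begin{pmatrix}q_1&f\\0&q_2\end{pmatrix}.
\]
Given $u_2$ as in the statement, solve $(\Delta_g+q_1)w=-fu_2$ with $w|_{\del M}=0$. By Green's formula and the hypothesis, $\del_\nu w=0$ on $\Gamma$. Hence $(u_1,u_2)\mapsto(u_1+w,u_2)$ is a bijection between the solutions of the two systems with boundary values supported in $\Gamma$, and it preserves the Cauchy data on $\Gamma$. By Corollary \ref{coro:gauge}(a), $V_1=\Phi^{-1}V_2\Phi$ with $d\Phi=0$ and $\Phi|_\Gamma=\id$. Thus $V_1=V_2$, that is, $f=0$.
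\end{proof}

\end{document}
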